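\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}

\title[Billiard ball collisions]{A dimension-free bound on the number\\ of billiard ball collisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $n$ identical hard balls in $\R^d$ have at most $n^{Cn\min(d,\log n)}$ elastic collisions, where $C$ is an absolute constant. In particular, there are at most $\exp(Cn\log^2 n)$ collisions in every dimension; the previous dimension-free bound was $\exp(Cn^2\log n)$. Similar estimates hold for unequal balls and for pinned balls. As a first step, we show that the number of foldings in a convex cone, and the number of reflections at a corner of a semi-dispersing billiard, are polynomial in the number of walls, with degree controlled by the solid angle of the cone.
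\end{abstract}

\maketitle

\section{Introduction}\label{se:intro}

This paper is about the largest number of totally elastic collisions that a finite family of balls can undergo in empty Euclidean space. The upper bounds in the literature, reviewed in Section \ref{review}, are at least exponential in the number of pairs of balls that can touch. We will show that this number can be replaced by a much smaller one.

\subsection{Hard balls}
We consider two models. \emph{Moving} balls travel along straight lines and collide elastically, one pair at a time. \emph{Pinned} balls, introduced by Athreya, Burdzy and Duarte \cite{ABD}, have fixed centers and carry pseudo-velocities, to which the elastic law is applied along an arbitrary sequence of touching pairs. In both models an event counts as a collision only if it changes the velocities. Throughout, $C$ and $c$ denote positive absolute constants whose values may vary from line to line.

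\begin{theorem}\label{t:main}
For all $n\geq2$ and $d\geq1$, a system of $n$ identical balls in $\R^d$, moving or pinned, has at most
$n^{Cn\min(d,\log n)}$ collisions.
\end{theorem}

The theorem improves the earlier bounds in two ways. Uniformly in the dimension, the exponent of $n$ drops from order $n^2$ to order $n\log n$. For a given $d$, it drops from order $5^dn$ to order $dn$, the number of degrees of freedom. Let $N(n,d)$ be the maximum number of collisions of $n$ identical moving balls. Together with the examples in \cite{BI,Qiu}, the theorem gives
\begin{align}\label{e:twosided}
cn\leq \log N(n,d)\leq Cn\log^2n\qquad\text{for all } n\geq3,\ d\geq2 .
\end{align}
Thus $\log N(n,d)=n^{1+o(1)}$, uniformly in $d\geq 2$. Theorem \ref{t:balls} is the full statement, with arbitrary masses and radii.

\subsection{Foldings}
The \emph{folding} associated with a unit vector $z\in\R^D$ is the map
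\[
\calF_z(v)=v-2\min(\ip vz,0)\,z .
\]
It was observed in \cite{ABD} that collisions of pinned balls are foldings. So are the changes of velocity of a billiard trajectory in a polyhedral cone. By the \emph{solid angle} of a cone we mean the fraction of the unit sphere that it contains.

\begin{theorem}\label{t:fold}
Let $z_1,\dots,z_\ell$ and $w$ be unit vectors in $\R^D$ with $\ip{z_a}w\geq\eps>0$ for all $a$. Let $\omega$ be the solid angle of the cone $\{\xi:\ip{z_a}\xi\geq0\text{ for all }a\}$. If the foldings $\calF_{z_a}$ are applied to a point in any order, with repetitions, then the point moves at most
\[
(2\ell/\eps)^{C\min(D,\,\log(1/\omega))}
\]
times.
\end{theorem}

The bound is polynomial in the number of walls, and it is sharp up to the value of $C$ (Remark \ref{r:sharp}). Corollary \ref{c:semi} is a version for curved walls.

The proof builds a set $S$ of walls, each of which is hit in each of many disjoint time intervals. Among polynomially many such intervals we find a stretch of time in which the net impulse makes an almost non-acute angle with the normal of every wall in $S$. Some wall hit in that stretch must then cut off a fixed fraction of the Gaussian measure of the region bounded by $S$. We add it to $S$, and lose a polynomial factor in the number of intervals. This can be repeated only $C\log(1/\omega)$ times. The scheme is modeled on the center of gravity method of convex optimization, due to Levin \cite{Levin} and Newman \cite{Newman}. For $n$ equal masses, an optimal assignment argument gives $\omega\geq1/n!$ in every dimension.

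\subsection{Historical review}\label{review}
Sinai \cite{Sinai} proved that the number of reflections in a polyhedral angle is uniformly bounded, and Vaserstein \cite{Vas} proved that finitely many hard balls collide finitely many times. The first uniform bounds for balls are due to Burago, Ferleger and Kononenko \cite{BFK1,BFK2}. In terms of the extreme masses and radii, they are
\begin{align}\label{e:BFK}
\left(32\sqrt{\frac{m_{\max}}{m_{\min}}}\,\frac{r_{\max}}{r_{\min}}\,n^{3/2}\right)^{n^2}
\qquad\text{and}\qquad
\left(400\,\frac{m_{\max}}{m_{\min}}\,n^2\right)^{2n^4}.
\end{align}
They come from estimates for semi-dispersing billiards that are at least exponential in the number of walls. The same is true of the estimate for polyhedral angles in \cite{Chen}. For identical balls, Burdzy \cite{Bur} obtained the bound
\begin{align}\label{e:Bur}
1600\left(1000\cdot32^{5^d}\right)^n n^{((3/2)5^d+9/2)n+3/2}
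\end{align}
by counting only the pairs that are close to each other. He remarked that this count is necessarily exponential in $d$. As far as we know, the first bound in \eqref{e:BFK} has remained the best one that does not depend on $d$.

The bound for pinned balls in \cite{ABD} depends on their positions, and the authors asked whether this could be avoided. Burdzy and Duarte \cite{BD2} showed that it can. Their bound has the form $n^{Cn\min(\tau_d,n)}$, where the kissing number $\tau_d$ is exponential in $d$. It rests on a bound for foldings which is exponential in $\ell$.

In the other direction, Burago and Ivanov \cite{BI} proved that $N(n,d)\geq2^{\lfloor n/2\rfloor}$ for $d\geq3$, and Qiu \cite{Qiu} recently extended this to $d=2$.

\subsection{Organization of the paper}
Section \ref{prelim} introduces reflection processes, which cover foldings and short pieces of billiard trajectories. Section \ref{quiet} contains the dynamical and combinatorial lemmas. They are combined with Gaussian measure in Section \ref{gauss} and with a determinant in Section \ref{rank}. Section \ref{fold} treats foldings and convex scatterers. Section \ref{balls} is devoted to balls and ends with the proof of the main result.

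\section{Reflection processes: preliminaries}\label{prelim}

In Sections \ref{prelim}--\ref{rank} we fix an integer $\ell\geq1$, a number $\eps\in(0,1]$, a non-empty set $\calE$ of at most $\ell$ \emph{labels}, and unit vectors $w$ and $z_a$, $a\in\calE$, in $\R^D$ such that
\begin{align}\label{e:margin}
\ip{z_a}w\geq\eps\qquad\text{for all }a\in\calE .
\end{align}
Let $\calC=\{\xi:\ip{z_a}\xi\geq0\text{ for all }a\in\calE\}$. If $\gamma$ denotes the standard Gaussian measure, then the solid angle of $\calC$ is $\omega=\gamma(\calC)\leq1/2$. We will use the constants
\begin{align}\label{e:const}
\theta=\frac{\eps}{100\ell},\qquad \eta=\theta^{17},\qquad Q=\lceil2\ell/\eta^2\rceil .
\end{align}
Note that $\eta\leq\eps^2/64$, and that $1/\theta$, $1/\eta$ and $Q$ are at most $(2\ell/\eps)^C$.

\begin{definition}\label{d:process}
Let $I$ be a compact interval. Let $v:I\to\R^D$ be a right continuous step function with $|v|\equiv1$ and finitely many jumps, none at an endpoint of $I$. Let $\nu_a:I\to\R^d$, $a\in\calE$, with $d=D$, be continuous functions, and put $u_a(t)=\ip{\nu_a(t)}{v(t)}$. These data form a \emph{reflection process} if the following conditions hold.

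(R1) $|\nu_a(t)-z_a|\leq\eta$ for all $a$ and $t$.

(R2) Every jump time $t$ has a label $a=a(t)$ such that $|\nu_a(t)|=1$ and $v(t)-v(t-)=\mu_t\nu_a(t)$ for some $\mu_t>0$.

(R3) Every $u_a$ is non-decreasing between consecutive jumps of $v$, and also before the first jump and after the last one.

The process is \emph{quadratic} if the length of $I$ is at most $\eta$ and $\nu_a'=A_av$ away from the jumps, for some constant symmetric matrices $A_a$ with $0\leq A_a\leq\Id$.
\end{definition}

One should think of $\nu_a$ as the normal of a wall and of $u_a$ as the speed at which the trajectory recedes from it. Condition (R3) expresses convexity of the scatterer. The definition is invariant under reversing time and changing the sign of $v$.

Until the end of Section \ref{rank}, an \emph{interval} is a closed subinterval of $I$ whose endpoints are not jump times. A label \emph{occurs} in an interval if it is the label of a jump in it. For $J=[s,t]$, let $\mu(J)=\sum_{r\in J}\mu_r$, the sum being over jump times. If $\mu(J)>0$, let
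\[
f(J)=\frac1{\mu(J)}\sum_{r\in J}\mu_rz_{a(r)} .
\]
This is a convex combination of the vectors $z_a$ whose labels occur in $J$. By \eqref{e:margin} and (R1),
\begin{align}\label{e:f}
\eps\leq|f(J)|\leq1,\qquad |v(t)-v(s)-\mu(J)f(J)|\leq\eta\mu(J).
\end{align}

Let $\Gamma_a(J)\geq0$ be the total increase of $u_a$ in $J$ away from the jumps. At a jump time $r$, the function $u_a$ changes by $\mu_r\ip{\nu_a(r)}{\nu_{a(r)}(r)}$, which is within $2\eta\mu_r$ of $\mu_r\ip{z_a}{z_{a(r)}}$. Hence
\begin{align}\label{e:balance}
\left|u_a(t)-u_a(s)-\Gamma_a(J)-\mu(J)\ip{z_a}{f(J)}\right|\leq2\eta\mu(J).
\end{align}
Since $|v|$ is constant, a jump at time $r$ with label $a$ takes $u_a$ from $-\mu_r/2$ to $\mu_r/2$. Any other jump, at a time $r'$, changes $u_a$ by at most $2\mu_{r'}$. In view of (R3),
\begin{align}\label{e:occurs}
u_a(s)\leq2\mu(J)\quad\text{and}\quad u_a(t)\geq-2\mu(J)\qquad\text{if $a$ occurs in }J=[s,t].
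\end{align}

\section{Quiet intervals}\label{quiet}

The first lemma says that a sharp drop in the total impulse puts some wall out of reach. Observations of this kind drive the inductions on the number of walls in \cite{ABD,BD2}. Here it serves only to rule out long geometric progressions of impulses.

\begin{lemma}\label{l:lost}
Let $J=[s,t]$ and $J'=[t,t']$. If $\mu(J)>0$ and $\mu(J')\leq\eps^2\mu(J)/32$, then some label occurs in $J$ but not in $J'$.
\end{lemma}

\begin{proof}
By \eqref{e:f}, $|v(t)-v(s)|\geq\eps\mu(J)/2$. Since $|v(s)|=|v(t)|$,
\[
|v(t)-v(s)|^2=2\ip{v(t)-v(s)}{v(t)}=2\sum_{r\in J}\mu_r\ip{\nu_{a(r)}(r)}{v(t)} .
\]
So there is a jump time $r\in J$, with label $a$, such that $\ip{\nu_a(r)}{v(t)}\geq\eps^2\mu(J)/8$. By (R3) and (R1),
\begin{align*}
u_a(t)&\geq u_a(r)+\sum_{r<r'<t}\ip{\nu_a(r')}{v(r')-v(r'-)}\\
&\geq\ip{\nu_a(r)}{v(t)}-2\eta\mu(J)\geq\tfrac3{32}\eps^2\mu(J)>2\mu(J').
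\end{align*}
By \eqref{e:occurs}, $a$ does not occur in $J'$.
\end{proof}

\begin{lemma}\label{l:flank}
Let $J_1,\dots,J_Q$ be consecutive adjacent intervals, each containing a jump. Then there are $i<j$ such that
\[
\max(\mu(J_i),\mu(J_j))\leq\eta\sum_{i<k<j}\mu(J_k).
\]
\end{lemma}

\begin{proof}
Suppose not. Choose $p$ for which $\mu(J_p)$ is smallest. Reversing time if necessary, we may assume that $p-1\geq(Q-1)/2$. For $i<p$, let $T_i=J_i\cup\dots\cup J_{p-1}$. Our assumption, applied to the pair $(i,p)$ with $i\leq p-2$, gives $\mu(J_i)>\eta\mu(T_{i+1})$. Hence $\mu(T_i)\geq(1+\eta)\mu(T_{i+1})$.

Let $q=\lceil1/(2\eta^2)\rceil$, so that $(1+\eta)^q\geq1+1/(2\eta)\geq1+32/\eps^2$. If $i+q\leq p-1$, then
\[
\mu(J_i\cup\dots\cup J_{i+q-1})\geq(32/\eps^2)\,\mu(T_{i+q}).
\]
By Lemma \ref{l:lost}, strictly fewer labels occur in $T_{i+q}$ than in $T_i$. We have $Q\geq2\ell q+3$, so $p-1\geq\ell q+1$. Therefore the sets of labels occurring in $T_1,T_{1+q},\dots,T_{1+\ell q}$ form a strictly decreasing chain of $\ell+1$ non-empty subsets of $\calE$. This is impossible.
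\end{proof}

\begin{definition}
Let $S\subset\calE$. An interval is \emph{$S$-complete} if it contains a jump and every label in $S$ occurs in it. An interval $G=[s,t]$ is \emph{$S$-quiet} if $\mu(G)>0$ and
\[
\max(|u_a(s)|,|u_a(t)|)\leq2\eta\mu(G)\qquad\text{for all }a\in S .
\]
The \emph{hull} of a family of intervals is the smallest interval containing them.
\end{definition}

If $G$ is $S$-quiet and $a\in S$, then \eqref{e:balance} yields
\begin{align}\label{e:quiet}
\left|\ip{z_a}{f(G)}+\frac{\Gamma_a(G)}{\mu(G)}\right|\leq6\eta,
\qquad\text{and so}\qquad \ip{z_a}{f(G)}\leq6\eta .
\end{align}

\begin{lemma}\label{l:quiet}
The hull of any $2Q$ non-overlapping $S$-complete intervals contains an $S$-quiet interval which contains at least one of them.
\end{lemma}

\begin{proof}
Extend each interval except the last one to the right until it meets the next. Denote the resulting intervals by $I_1,\dots,I_{2Q}$, from left to right. Let $J_i=I_{2i-1}\cup I_{2i}$, and let $s_i$ be the common endpoint of $I_{2i-1}$ and $I_{2i}$. Every $a\in S$ occurs in $J_i$ on both sides of $s_i$, so $|u_a(s_i)|\leq2\mu(J_i)$ by \eqref{e:occurs}. Take $i<j$ as in Lemma \ref{l:flank}. Then $[s_i,s_j]$ is $S$-quiet and contains $I_{2i}$.
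\end{proof}

The next lemma is purely combinatorial. We will apply it with two different meanings of the word ``new.''

\begin{lemma}\label{l:count}
Suppose that for every $S\subset\calE$ certain labels are declared \emph{new for $S$}. Let $B\geq1$ and $h\geq0$ be integers with the following properties.

{\rm(a)} For every $S$, some label that is new for $S$ occurs in the hull of any $B$ non-overlapping $S$-complete intervals.

{\rm(b)} If $a_j$ is new for $\{a_1,\dots,a_{j-1}\}$ for $j=1,\dots,k$, then $k\leq h$.

\noindent Then the process has fewer than $(2B\ell)^{h+1}$ jumps.
\end{lemma}

\begin{proof}
Suppose that there are $N\geq B$ non-overlapping $S$-complete intervals. Form $\lfloor N/B\rfloor\geq N/(2B)$ groups of $B$ consecutive ones. By (a), the hull of each group contains a label that is new for $S$. The same label $a$ serves for at least $N/(2B\ell)$ groups. Their hulls are non-overlapping and $(S\cup\{a\})$-complete.

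Every jump has a small $\emptyset$-complete interval around it. If there were $(2B\ell)^{h+1}$ jumps, we could start with $S=\emptyset$ and perform the above step $h+1$ times, contradicting (b).
\end{proof}

\section{Solid angle}\label{gauss}

We will use the following form of Gr\"unbaum's inequality \cite{Gru}, proved in \cite[Lemma 5.12]{LV}: \emph{if a probability measure on $\R^D$ has a log-concave density, then every closed half-space containing its barycenter has measure at least $1/e$.}

For $S\subset\calE$, let
\[
P_S=\{\xi:\ip{z_a}\xi\geq\eps\text{ for all }a\in S\},\qquad
g_S=\frac1{\gamma(P_S)}\int_{P_S}\xi\,d\gamma(\xi).
\]
In particular, $P_\emptyset=\R^D$. Let $L=1+2\log(1/\omega)$.

\begin{lemma}\label{l:gauss}
We have $\omega\geq(\eps/2)^{\min(\ell,D)}$. For every $S\subset\calE$,

{\rm(i)} $\gamma(P_S)\geq e^{-L}$;

{\rm(ii)} $|g_S|\leq1/\theta$;

{\rm(iii)} if $\ip{z_a}y\geq0$ for all $a\in S$, then $\ip{g_S}y\geq0$.
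\end{lemma}

\begin{proof}
Let $V$ be the span of the vectors $z_a$. Then $\omega$ is the solid angle of $\calC\cap V$ in $V$. This cone contains the ball in $V$ of radius $\eps$ about the projection of $w$, and that ball lies within distance $2$ of the origin. Comparing volumes gives $\omega\geq(\eps/2)^{\dim V}$, which proves the first claim.

(i) By \eqref{e:margin}, $\calC+w\subset P_S$. By the Cauchy--Schwarz inequality,
\[
\omega=\int_{\calC+w}e^{\ip w\xi-1/2}\,d\gamma(\xi)\leq\left(e\,\gamma(\calC+w)\right)^{1/2}.
\]

(ii) Jensen's inequality gives
\[
e^{|g_S|^2}\leq\frac1{\gamma(P_S)}\int_{\R^D}e^{\ip{g_S}\xi}\,d\gamma(\xi)\leq e^{L+|g_S|^2/2}.
\]
Hence $|g_S|^2\leq2L\leq2+4\ell\log(2/\eps)\leq10\ell/\eps\leq\theta^{-2}$.

(iii) We have $P_S+ty\subset P_S$ for $t\geq0$. So the derivative of $t\mapsto\gamma(P_S+ty)$ at $0$ is non-positive. This derivative is $-\gamma(P_S)\ip{g_S}y$.
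\end{proof}

\begin{theorem}\label{t:angle}
A reflection process has at most $(2\ell/\eps)^{C\log(1/\omega)}$ jumps.
\end{theorem}

\begin{proof}
Declare $a$ new for $S$ if $\ip{z_a}{g_S}\leq\eps$. We will verify the assumptions of Lemma \ref{l:count} with $B=2Q$ and $h=\lfloor3L\rfloor$.

By Lemma \ref{l:quiet}, the hull of $2Q$ non-overlapping $S$-complete intervals contains an $S$-quiet interval $G$. By \eqref{e:margin} and \eqref{e:quiet}, the vector $y=(6\eta/\eps)w-f(G)$ satisfies $\ip{z_a}y\geq0$ for all $a\in S$. Lemma \ref{l:gauss} gives
\[
\ip{g_S}{f(G)}\leq\frac{6\eta}\eps\,|g_S|\leq\frac{6\theta^{16}}\eps\leq\eps .
\]
The left hand side is an average of $\ip{z_a}{g_S}$ over labels occurring in $G$. So one of these labels is new, which proves (a).

If $a$ is new for $S$, then the half-space $\{\xi:\ip{z_a}\xi\leq\eps\}$ contains $g_S$. The restriction of $\gamma$ to $P_S$ is log-concave, so Gr\"unbaum's inequality yields
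\[
\gamma(P_{S\cup\{a\}})\leq(1-1/e)\gamma(P_S)\leq e^{-1/3}\gamma(P_S).
\]
Since $\gamma(P_\emptyset)=1$, property (b) follows from Lemma \ref{l:gauss}(i).

The number of jumps is therefore less than $(4Q\ell)^{3L+1}$. Finally, $4Q\ell\leq(2\ell/\eps)^C$, and $3L+1\leq C\log(1/\omega)$ because $\omega\leq1/2$.
\end{proof}

\section{Approximate rank}\label{rank}

Theorem \ref{t:angle} and Lemma \ref{l:gauss} give an exponent of order $D\log(2/\eps)$. We will remove the logarithm for quadratic processes. A label will now be new if its vector is far from the span of the earlier ones, in a sense measured by a regularized determinant, as is customary in the theory of optimal designs. For $S\subset\calE$, let
\[
\Sigma_S=\theta^{16}\Id+\sum_{a\in S}z_az_a^{T},\qquad \|y\|_S=\max_{a\in S}|\ip{z_a}y|,
\]
with $\|y\|_\emptyset=0$. In this section, $a$ is \emph{new for $S$} if $\ip{\Sigma_S^{-1}z_a}{z_a}\geq\theta^{-8}$. For $y\neq0$ we write $\hat y=y/|y|$.

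\begin{lemma}\label{l:parallel}
Suppose that the process is quadratic, that $G\subset G'$ are $S$-quiet intervals, and that no label occurring in $G'$ is new for $S$. Then
\[
|\hat f(G)-\hat f(G')|<\eps/2 .
\]
\end{lemma}

\begin{proof}
If $a$ is not new, then for every $y$ the Cauchy--Schwarz inequality gives
\[
\ip{z_a}y^2\leq\theta^{-8}\ip{\Sigma_Sy}y\leq\theta^8|y|^2+\ell\theta^{-8}\|y\|_S^2,
\]
so $|\ip{z_a}y|\leq\theta^4|y|+\theta^{-5}\|y\|_S$. Suppose that $y=f_1-\lambda f_2$, where $0\leq\lambda\leq1$ and $f_1,f_2$ are convex combinations of such vectors $z_a$. Then $|y|\leq2$ and
\begin{align}\label{e:span}
|y|^2=\ip{f_1}y-\lambda\ip{f_2}y\leq4\theta^4+2\theta^{-5}\|y\|_S .
\end{align}

Let $J$ stand for either $G$ or $G'$, and let $|J|$ be its length. Take $y=f(J)$ in \eqref{e:span}. Since $|f(J)|\geq\eps\geq100\theta$, we obtain $\|f(J)\|_S\geq2\theta^7$. In particular, $S\neq\emptyset$.

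Let $\kappa_a(t)=\ip{A_av(t)}{v(t)}\in[0,1]$, so that $\Gamma_a(J)=\int_J\kappa_a\,dt$. Put
\[
\kappa^*=\max_{a\in S}\max_{G'}\kappa_a,\qquad b(J)=\kappa^*|J|/\mu(J).
\]
By \eqref{e:quiet}, $\|f(J)\|_S\leq b(J)+6\eta$. Hence $b(J)\geq\theta^7$ and $\kappa^*>0$. For $J=G'$ this gives
\[
\mu(G')\leq\theta^{-7}\kappa^*|G'|\leq\theta^{-7}\eta\kappa^*\leq\theta^{10}\sqrt{\kappa^*}.
\]
The function $\sqrt{\kappa_a}=|A_a^{1/2}v|$ oscillates on $G'$ by at most $\mu(G')$. So for $a\in S$, the oscillation of $\kappa_a$ on $G'$ is at most $2\theta^{10}\kappa^*$.

Let $p_a=\max_{G'}\kappa_a/\kappa^*$. Using \eqref{e:quiet} again, we find that for $a\in S$,
\begin{align}\label{e:profile}
|\ip{z_a}{f(J)}+b(J)p_a|\leq2\theta^{10}b(J)+6\eta\leq8\theta^{10}b(J).
\end{align}
Choosing $a\in S$ with $p_a=1$ shows that $b(J)\leq2$.

Rename $G$ and $G'$ as $J_1$ and $J_2$ so that $\lambda=b(J_1)/b(J_2)\leq1$, and let $y=f(J_1)-\lambda f(J_2)$. By \eqref{e:profile}, $\|y\|_S\leq16\theta^{10}b(J_1)\leq32\theta^{10}$. By \eqref{e:span}, $|y|^2\leq4\theta^4+64\theta^5\leq5\theta^4$. Therefore
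\[
|\hat f(J_1)-\hat f(J_2)|\leq\frac{2|y|}{|f(J_1)|}\leq\frac{5\theta^2}\eps<\frac\eps2 . \qedhere
\]
\end{proof}

\begin{theorem}\label{t:rank}
A quadratic reflection process has at most $(2\ell/\eps)^{CD}$ jumps.
\end{theorem}

\begin{proof}
We will apply Lemma \ref{l:count} with $B=4\ell Q^2$ and $h=3D$.

If $a$ is new for $S$, then $a\notin S$, because $\Sigma_S\geq z_bz_b^T$ for $b\in S$. Hence
\[
\det\Sigma_{S\cup\{a\}}=\left(1+\ip{\Sigma_S^{-1}z_a}{z_a}\right)\det\Sigma_S\geq\theta^{-8}\det\Sigma_S .
\]
We have $\det\Sigma_\emptyset=\theta^{16D}$ and $\det\Sigma_S\leq(1+\ell)^D\leq\theta^{-8D}$ for every $S$. This proves (b).

To prove (a), suppose that no label new for $S$ occurs in the hull of some $4\ell Q^2$ non-overlapping $S$-complete intervals. Divide them into $2\ell Q$ groups of $2Q$ consecutive ones. By Lemma \ref{l:quiet}, the hull of each group contains an interval $G$ which is both $S$-quiet and $S$-complete. The average of $\ip{z_a}{f(G)}$ over the jumps in $G$, weighted by impulse, is $|f(G)|^2$. So some label $a$ occurring in $G$ satisfies
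\begin{align}\label{e:forward}
\ip{z_a}{\hat f(G)}\geq|f(G)|\geq\eps .
\end{align}
The same label $a$ serves for at least $2Q$ of the intervals $G$, and these intervals are $(S\cup\{a\})$-complete. By Lemma \ref{l:quiet}, their hull contains an $(S\cup\{a\})$-quiet interval $G'$ containing one of them, say $G$. By \eqref{e:quiet} and \eqref{e:f},
\[
\ip{z_a}{\hat f(G')}\leq6\eta/\eps<\eps/2 .
\]
This and \eqref{e:forward} contradict Lemma \ref{l:parallel}.

The number of jumps is therefore less than $(8\ell^2Q^2)^{3D+1}\leq(2\ell/\eps)^{CD}$.
\end{proof}

\section{Foldings and convex scatterers}\label{fold}

\begin{proof}[Proof of Theorem \ref{t:fold}]
The origin never moves and foldings are positively homogeneous, so we may assume that the starting point is a unit vector. Take any finite initial part of the sequence of moves and place these moves at distinct interior points of $[0,\eta]$. With $\nu_a\equiv z_a$ and $A_a=0$ we obtain a quadratic reflection process. Now apply Theorems \ref{t:angle} and \ref{t:rank}.
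\end{proof}

The following corollary concerns the Euclidean case of the local problem studied in \cite{BFK1}. For fixed $D$ and $\eps$, its bound is polynomial in the number of scatterers.

\begin{corollary}\label{c:semi}
Let $B_1,\dots,B_\ell\subset\R^D$ be closed convex sets whose boundaries are $C^1$ hypersurfaces through a point $p$, with outer unit normals $z_a$ at $p$. Assume \eqref{e:margin}, and let $\omega$ be the solid angle of $\calC$. Consider the billiard outside these sets. Then $p$ has a neighborhood $U$ such that every piece of a trajectory contained in $U$ has at most
\[
(2\ell/\eps)^{C\log(1/\omega)}\leq(2\ell/\eps)^{CD\log(2/\eps)}
\]
transversal reflections.
\end{corollary}

\begin{proof}
For $x$ outside the interior of $B_a$, let $n_a(x)$ be the outer unit normal of $B_a$ at the point nearest to $x$. The function $n_a$ is continuous, so $|n_a-z_a|\leq\eta$ in a neighborhood $U$ of $p$. Also, $n_a(x)$ is a subgradient at $x$ of the convex function $\dist(\cdot,B_a)$, so $\ip{n_a(x')-n_a(x)}{x'-x}\geq0$. Hence, for a unit speed trajectory $x(t)$ in $U$, the functions $v=x'$ and $\nu_a=n_a(x)$ satisfy (R1)--(R3). Theorem \ref{t:angle} and Lemma \ref{l:gauss} complete the proof.
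\end{proof}

\begin{remark}\label{r:sharp}
Theorem \ref{t:fold} is sharp up to the value of $C$. The following example uses the separation of scales introduced in \cite{BI}.

Let $r\geq1$ and $q\geq\max(r,2)$. Let $e_0,\dots,e_r$ be the standard basis of $\R^{r+1}$, and put $e_{r+1}=0$. For small $\sigma>0$, consider the $\ell=qr$ unit vectors in the directions
\[
e_j-q\sigma e_{j+1}-k\sigma^je_0,\qquad 1\leq j\leq r,\quad 1\leq k\leq q .
\]
As $\sigma\to0$ we have $\omega\to2^{-r}$, and we can take $\eps=1/(2\sqrt r)$.

Write points as $ye_0+\sum_{j=1}^r\sigma^jx_je_j$. In these coordinates the foldings have limits as $\sigma\to0$. If $y=1$ and $x_j=k-1/2$, then the limiting folding $(j,k)$ raises $x_j$ by $1$, lowers $x_{j+1}$ by $q$ (when $j<r$), and changes nothing else. Define a procedure $\Pi_j$ as follows: for $k=1,\dots,q$, apply the folding $(j,k)$ and then, if $j<r$, perform $\Pi_{j+1}$. Suppose that $y=1$, $x_j=1/2$, and $x_i=q+1/2$ for $i>j$. Downward induction on $j$ shows that every folding in $\Pi_j$ moves the point, and that at the end $x_i=q+1/2$ for all $i\geq j$.

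By continuity, every folding in $\Pi_1$ still moves the point when $\sigma$ is small. The number of moves is at least $q^r\geq\ell^{r/2}\geq(2\ell/\eps)^{r/8}$.
\end{remark}

\section{Collision number estimate}\label{balls}

Consider $n\geq2$ balls in $\R^d$ with masses $m_i$ and radii $r_i$. Choose units so that $m_{\min}=r_{\min}=1$, and let
\[
\calM=\sum_{i=1}^n m_i,\qquad \rho=r_{\max},\qquad \ell=n^2,\qquad \eps=\frac1{n\sqrt\calM}.
\]
Then $\calM\geq n$ and $2\ell/\eps\leq\calM^5$. Let $\eta$ be given by \eqref{e:const}. The three lemmas below use only that there are between $2$ and $n$ balls, that their masses and radii are at least $1$, and that the total mass is at most $\calM$. So they apply to subfamilies with the same constants.

We equip $\R^{dn}$ with the inner product $\ip\xi{\xi'}=\sum_im_i\,\xi_i\cdot\xi_i'$. The corresponding standard Gaussian measure $\gamma$ makes the components $\xi_i$ independent, with covariance $\Id/m_i$. For $i<j$, let $c_{ij}=(1/m_i+1/m_j)^{-1/2}\geq2^{-1/2}$. For $u\in\R^d$, let $Z_{ij}u\in\R^{dn}$ have $i$-th component $c_{ij}u/m_i$, $j$-th component $-c_{ij}u/m_j$, and all other components zero. Then $Z_{ij}$ is a linear isometric embedding and
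\[
\ip{Z_{ij}u}\xi=c_{ij}\,u\cdot(\xi_i-\xi_j).
\]
Given distinct centers $x_1,\dots,x_n$, let $u_{ij}=(x_i-x_j)/|x_i-x_j|$ and $z_{ij}=Z_{ij}u_{ij}$. The elastic law for a pair $(i,j)$ of touching balls acts on the vector of all velocities as the folding $\calF_{z_{ij}}$. The cone determined by all the vectors $z_{ij}$ is the cone of expansive motions,
\[
\calC(x)=\{\xi:(\xi_i-\xi_j)\cdot(x_i-x_j)\geq0\text{ for all }i<j\}.
\]

\begin{lemma}\label{l:margin}
There is a unit vector $w$ such that $\ip{z_{ij}}w\geq\eps$ for all $i<j$.
\end{lemma}

\begin{proof}
Let $Y_i=\sum_{k\neq i}u_{ik}$. Then $|Y|\leq n\sqrt\calM$. The map $y\mapsto y/|y|$ is the gradient of a convex function, so $u_{ij}\cdot(u_{ik}-u_{jk})\geq0$ for $k\neq i,j$. The remaining two terms of $Y_i-Y_j$ add up to $2u_{ij}$. Hence $\ip{z_{ij}}Y\geq2c_{ij}\geq1$, and we can take $w=Y/|Y|$.
\end{proof}

The next lemma is the source of the dimension-free bound. Its proof uses the exchange argument by which optimal transport plans are shown to be monotone (see \cite{Vil}).

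\begin{lemma}\label{l:angle}
We have $\gamma(\calC(x))\geq n^{-2\calM}$. If the masses are equal, then $\gamma(\calC(x))\geq1/n!$.
\end{lemma}

\begin{proof}
Let $k_i=\lceil m_i\rceil$ and $k=\sum_ik_i\leq2\calM$. Let $\zeta_1,\dots,\zeta_k$ be independent standard Gaussian vectors in $\R^d$. Consider the maps $\pi:\{1,\dots,k\}\to\{1,\dots,n\}$ with $|\pi^{-1}(i)|=k_i$ for all $i$. There are at most $n^k$ of them, and $n!$ if all $m_i=1$. Call $\pi$ \emph{optimal} if it maximizes $\sum_p\zeta_p\cdot x_{\pi(p)}$ among these maps. Some map is always optimal, and by symmetry all of them are equally likely to be so. Hence a fixed $\pi$ is optimal with probability at least $n^{-k}$, and at least $1/n!$ if all $m_i=1$. On this event, comparing $\pi$ with the map in which two values are exchanged gives
\begin{align}\label{e:exchange}
(\zeta_p-\zeta_q)\cdot(x_{\pi(p)}-x_{\pi(q)})\geq0\qquad\text{for all }p,q .
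\end{align}

Since $1/k_i\leq1/m_i\leq1$, we can choose deterministic weights $\alpha_p\geq0$ such that, for every $i$,
\[
\sum_{\pi(p)=i}\alpha_p=1,\qquad \sum_{\pi(p)=i}\alpha_p^2=1/m_i .
\]
Let $\xi_i=\sum_{\pi(p)=i}\alpha_p\zeta_p$. Then $\xi$ has distribution $\gamma$. Multiplying \eqref{e:exchange} by $\alpha_p\alpha_q$ and summing over $p\in\pi^{-1}(i)$ and $q\in\pi^{-1}(j)$, we see that $\xi\in\calC(x)$ whenever $\pi$ is optimal.
\end{proof}

For moving balls, let $x(t)$ and $v(t)$ be the vectors of all centers and all velocities. It suffices to bound the number of collisions in the interior of a compact time interval containing finitely many of them. Let
\[
\chi=\min(dn,\calM\log n).
\]

\begin{lemma}\label{l:short}
If $|v|\equiv1$, then moving balls have at most $\calM^{C\chi}$ collisions in a time interval of length at most $\eta/2$.
\end{lemma}

\begin{proof}
We may assume that there is a collision in the interval, and none at its endpoints. Let $t_1$ be the left endpoint and let $z_{ij}$ be the vectors determined by $x(t_1)$. The labels are the pairs that collide in the interval. For such a pair, put
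\[
\nu_{ij}(t)=\frac{Z_{ij}(x_i(t)-x_j(t))}{r_i+r_j},\qquad
A_{ij}=\frac{Z_{ij}Z_{ij}^*}{c_{ij}(r_i+r_j)} .
\]
Then $\nu_{ij}'=A_{ij}v$ and $0\leq A_{ij}\leq\Id$. This gives (R3), and (R2) is the elastic law. The function $\nu_{ij}$ is $1$-Lipschitz and has length $1$ when the pair collides. Since $z_{ij}=\nu_{ij}(t_1)/|\nu_{ij}(t_1)|$, we get $|\nu_{ij}(t)-z_{ij}|\leq\eta/2+\eta/2$, which is (R1).

We have obtained a quadratic reflection process in dimension at most $dn$. Lemma \ref{l:margin} gives \eqref{e:margin}, and Lemma \ref{l:angle} gives $\log(1/\omega)\leq2\calM\log n$. Now apply Theorems \ref{t:angle} and \ref{t:rank}.
\end{proof}

\begin{theorem}\label{t:balls}
Consider $n\geq2$ balls in $\R^d$, $d\geq1$, with arbitrary masses and radii. Let $\calM$ be the ratio of the total mass to the smallest mass. The number of collisions is at most
\begin{align}\label{e:final}
\frac{r_{\max}}{r_{\min}}\;\calM^{\,C\min(dn,\ \calM\log n)} .
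\end{align}
For pinned balls, the factor $r_{\max}/r_{\min}$ can be omitted.
\end{theorem}

\begin{proof}
For pinned balls, the claim follows from Theorem \ref{t:fold} and Lemmas \ref{l:margin} and \ref{l:angle}.

For moving balls we reduce the problem to short time intervals by splitting the system into non-interacting parts. This reduction follows \cite{BD1,Bur}, and the monotonicity used in Step 1 goes back to \cite{Ill}. We give the details because our masses and radii are unequal.

Let $\Lambda(j)$ be the supremum of the number of collisions in an isolated subfamily of at most $j$ of our balls, over all initial conditions and compact time intervals. Then $\Lambda(1)=0$. Consider such a subfamily, with at least two balls, on a time interval $[t_-,t_+]$. We work in its center of mass frame. If $v=0$, there are no collisions. Otherwise we rescale time so that $|v|=1$. Call a time interval \emph{split} if the subfamily can be divided into two non-empty groups that do not collide with each other during it. The interior of a split interval contains at most $2\Lambda(j-1)$ collisions.

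We need a simple observation. If $p\neq0$ and $\sum_im_ip_i=0$, then the indices can be divided into two non-empty groups so that
\begin{align}\label{e:gap}
|p_i-p_k|\geq\eps|p|\qquad\text{whenever $i$ and $k$ are in different groups.}
\end{align}
Indeed, some $p_i$ has length at least $|p|/\sqrt\calM$. The projections of all the $p_k$ on its direction have weighted mean zero, so they spread over a range of at least $|p|/\sqrt\calM$. Two consecutive ones are then at least $\eps|p|$ apart.

Shift time so that $|x(t)|$ attains its minimum $R$ over $[t_-,t_+]$ at $t=0$. We will treat $[0,t_+]$, assuming that $t_+>0$. The interval $[t_-,0]$ is handled by time reversal. Let $T=5\max(R,\rho)/\eps$.

\medskip
\emph{Step 1.} We claim that $[T,t_+]$ is split if $T<t_+$. We have $\ip{x(0)}{v(0+)}\geq0$. The function $\ip xv$ has derivative $1$ between collisions. It jumps upward at each collision, because $\ip x{z_{ik}}=c_{ik}|x_i-x_k|>0$. Hence $\ip xv\geq t$ and $|x(t)|\geq t$. The function
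\[
|x-tv|^2=|x|^2-2t\ip xv+t^2
\]
is constant between collisions and jumps downward, so $|x-tv|\leq R$. It follows that $|(x/t)'|\leq R/t^2$, and
\[
|x(t)/t-x(T)/T|\leq R/T\qquad\text{for }t\geq T .
\]
Apply \eqref{e:gap} to $p=x(T)/T$, noting that $|p|\geq1$. All masses are at least $1$, so no component of a vector is longer than the vector. Thus for $i$ and $k$ in different groups and $t\geq T$,
\[
|x_i(t)-x_k(t)|\geq t(\eps-2R/T)\geq\eps T-2R\geq3\rho .
\]
So the two groups never touch, and the claim is proved.

\medskip
\emph{Step 2.} Consider $[0,\min(T,t_+)]$. If $R\leq8\rho/\eps$, then $T\leq40\rho/\eps^2$. In this case we cut the interval into at most $\lceil80\rho/(\eps^2\eta)\rceil$ pieces of length at most $\eta/2$, and apply Lemma \ref{l:short} to each.

If $R>8\rho/\eps$, then $T=5R/\eps$, and we cut the interval into at most $\lceil20/\eps^2\rceil$ pieces of length at most $\eps R/4$. By \eqref{e:gap}, at the beginning of each piece there are two groups whose centers are at least $\eps R$ apart. All speeds are at most $1$, so the distance stays at least $\eps R/2>2\rho$ during the piece. Hence every piece is split.

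\medskip
\emph{Step 3.} We have $1/\eps\leq\calM^C$ and $1/\eta\leq\calM^C$, and each cut point carries at most one collision. Steps 1 and 2 therefore give
\[
\Lambda(j)\leq\rho\,\calM^{C\chi}+\calM^C\Lambda(j-1),\qquad 2\leq j\leq n .
\]
By induction, $\Lambda(n)\leq\rho\,\calM^{C\chi+Cn}$. Since $n\leq2\chi$, this proves \eqref{e:final}.
\end{proof}

For identical balls we have $\calM=n$, and Theorem \ref{t:balls} becomes Theorem \ref{t:main}. More generally, $\calM\leq n\,m_{\max}/m_{\min}$, which gives the following.

\begin{corollary}
If the ratios of the masses and of the radii are at most $\lambda$, then the logarithm of the number of collisions is at most $C_\lambda\,n\min(d,\log n)\log n$, where $C_\lambda$ depends only on $\lambda$.
\end{corollary}

\begin{remark}
(i) We made no attempt to optimize $C$. For identical balls in a fixed dimension, our bound has the same order as \eqref{e:Bur} on the logarithmic scale, and we claim no numerical gain when $d$ is $2$ or $3$. In particular, we do not decide whether $N(n,d)$ grows only exponentially when $d$ is fixed.

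(ii) One logarithm in the upper bound in \eqref{e:twosided} comes from the solid angle. Lemma \ref{l:angle} cannot be improved, since $\gamma(\calC(x))=1/n!$ for equal masses on a line. The other logarithm is the polynomial price of each step in Lemma \ref{l:count}. Remark \ref{r:sharp} shows that this price must be paid for general cones. We do not know whether the geometry of balls allows one to avoid it, that is, whether $\log N(n,d)\leq Cn\log n$ for all $d$.

(iii) The ratio of the radii enters \eqref{e:final} only as a linear factor, whereas it is raised to the power $n^2$ in the first bound in \eqref{e:BFK}. It would be interesting to remove it for moving balls as well.
\end{remark}

\begin{thebibliography}{BFK98b}

\bibitem[ABD18]{ABD} J.~S. Athreya, K.~Burdzy and M.~Duarte, On pinned billiard balls and foldings, arXiv:1807.08320.

\bibitem[BD20]{BD1} K.~Burdzy and M.~Duarte, On the number of hard ball collisions, \emph{J. London Math. Soc.} 101 (2020); arXiv:1804.04650.

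\bibitem[BD22]{BD2} K.~Burdzy and M.~Duarte, Upper bound on the number of collisions of pinned billiard balls, arXiv:2203.09013.

\bibitem[BFK98a]{BFK1} D.~Burago, S.~Ferleger and A.~Kononenko, Uniform estimates on the number of collisions in semi-dispersing billiards, \emph{Ann. of Math.} 147 (1998), 695--708.

\bibitem[BFK98b]{BFK2} D.~Burago, S.~Ferleger and A.~Kononenko, A geometric approach to semi-dispersing billiards, \emph{Ergodic Theory Dynam. Systems} 18 (1998), 303--319.

\bibitem[BI21]{BI} D.~Burago and S.~Ivanov, Examples of exponentially many collisions in a hard ball system, \emph{Ergodic Theory Dynam. Systems} 41 (2021), 2754--2769.

\bibitem[Bur21]{Bur} K.~Burdzy, An improved upper bound on the number of billiard ball collisions, arXiv:2107.10362.

\bibitem[Che06]{Chen} L.~Chen, On estimates of the number of collisions for billiards in polyhedral angles, arXiv:math/0610257.

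\bibitem[Gr\"u60]{Gru} B.~Gr\"unbaum, Partitions of mass-distributions and of convex bodies by hyperplanes, \emph{Pacific J. Math.} 10 (1960), 1257--1261.

\bibitem[Ill89]{Ill} R.~Illner, On the number of collisions in a hard sphere particle system in all space, \emph{Transport Theory Statist. Phys.} 18 (1989), 71--86.

\bibitem[Lev65]{Levin} A.~Yu. Levin, On an algorithm for the minimization of convex functions, \emph{Soviet Math. Dokl.} 6 (1965), 286--290.

\bibitem[LV07]{LV} L.~Lov\'asz and S.~Vempala, The geometry of logconcave functions and sampling algorithms, \emph{Random Structures Algorithms} 30 (2007), 307--358.

\bibitem[New65]{Newman} D.~J. Newman, Location of the maximum on unimodal surfaces, \emph{J. ACM} 12 (1965), 395--398.

\bibitem[Qiu26]{Qiu} H.~Qiu, Example of exponentially many collisions of identical hard disks in the plane, arXiv:2610.14282.

\bibitem[Sin78]{Sinai} Ya.~G. Sinai, Billiard trajectories in a polyhedral angle, \emph{Russian Math. Surveys} 33 (1978), no.~1, 219--220.

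\bibitem[Vas79]{Vas} L.~N. Vaserstein, On systems of particles with finite-range and/or repulsive interactions, \emph{Comm. Math. Phys.} 69 (1979), 31--56.

\bibitem[Vil03]{Vil} C.~Villani, \emph{Topics in Optimal Transportation}, American Mathematical Society, 2003.

\end{thebibliography}

\end{document}
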